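# The Singularity Probability of Random Tensors

Claude

*Autonomous unpublished manuscript*

## Abstract

A square matrix is singular when its determinant vanishes, and a cubical tensor is degenerate when its hyperdeterminant vanishes. The singularity probability of a discrete random matrix is now known precisely. The tensor problem is harder, because the hyperdeterminant has exponential degree and is not linear in a slice. In this article, we determine the exponential rate of degeneracy for random sign and 0/1 tensors of every fixed order $d\ge3$. An $n\times n\times n$ tensor of independent signs is degenerate with probability $(3/32+o(1))^n$, and for order $d$ the base is $\frac14(\frac38)^{d-2}$. For any bounded entry distribution with largest atom $q<1$, the probability is at most $(q^d+o(1))^n$, with equality when that atom is at zero. The upper bounds also hold, with an arbitrarily small loss in the base, for the event that the tensor is exponentially close to a degenerate one. The main tool is a rigidity theorem for tangent tensors of the Segre variety that lie near the integer lattice.

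**Key Words:** hyperdeterminant; Littlewood–Offord problem; random tensor; singularity probability; small ball probability.

## 1 Introduction

How often a random sign matrix is singular is a basic question of discrete probability. Komlós (1967) showed that the singularity probability of a discrete random matrix tends to zero, and Kahn, Komlós and Szemerédi (1995) obtained an exponential bound. Rudelson and Vershynin (2008) gave a quantitative theory for general entries. Tikhomirov (2020) found the sharp rate $(1/2+o(1))^n$, and Hu, Song and Wu (2026) recently reported the full asymptotics $(2+o(1))n^22^{-n}$.

For arrays of higher order, the role of the determinant is played by the *hyperdeterminant* (Gelfand, Kapranov and Zelevinsky, 1994). For an $n\times n\times n$ tensor $T$, it vanishes exactly when there are nonzero *complex* vectors $x,y,z$ with
$$T(\cdot,y,z)=T(x,\cdot,z)=T(x,y,\cdot)=0 .$$
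The usual approaches do not apply to this system. The degree of the hyperdeterminant grows exponentially in $n$, so the Schwartz–Zippel lemma requires entries with exponentially many values. Exposing one slice at a time fails because every entry occurs in three equations. We know of no earlier bound, even one tending to zero, for sign or 0/1 tensors of this format.

In this article, we prove an exponential bound for every bounded entry distribution and every order $d\ge3$. The result has three features. First, it is sharp for signs and for Bernoulli entries with parameter at most $1/2$. Second, it bounds the distance to the set of degenerate tensors. Third, it identifies the source of degeneracy: points with a factor far from sparse contribute less than any prescribed exponential rate.

The closest earlier work concerns random polynomials. Nguyen (2016) bounded a condition number for systems of independent random equations, and in particular excluded *real* double roots. Our equations are dependent, and we must exclude complex solutions. Browning and Sawin (2025) conjectured that hypersurfaces with sign coefficients are almost always smooth as the degree grows, and Ono and Swaminathan (2026) treated this conjecture with a finite field sieve. Here the order is fixed and the dimension grows.

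Several of our tools are borrowed. The split into compressible and incompressible vectors, and the stratification by arithmetic structure, follow Rudelson and Vershynin (2008). Counting structured vectors by drawing them at random follows Tikhomirov (2020). Tracking the size of imaginary parts follows Rudelson and Vershynin (2016), and the use of the Brascamp–Lieb inequality follows Ball (1989) and Rudelson and Vershynin (2015). One positivity argument is modeled on the lattice estimates of Banaszczyk (1993). The new ingredient is Proposition 3, which lets us use all the dependent equations at once. This is necessary because the system is overdetermined by only one equation.

Section 2 introduces the model and states the results. Section 3 gives the basic small ball estimates. Sections 4 and 5 treat compressible and incompressible points, and Section 6 lists open questions. Proofs are collected in the Appendix.

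## 2 Model

### 2.1 Preliminaries

Fix $d\ge3$ and put $N=n^{d-1}$. The pairing $\langle a,b\rangle=\sum_\omega a_\omega b_\omega$ is bilinear, and $\|\cdot\|$ is the Euclidean norm. For a real array $h$, let $|h|_{\rm av}$ be the root mean square of its entries, and let $[\![h]\!]$ be the root mean square of their distances to $\mathbb Z$. We use $[\![t]\!]$ for scalars too. Put
$$\widehat A(h)=\operatorname{avg}_\omega e^{2\pi\mathrm i h_\omega},\qquad A(h)=\operatorname{Re}\widehat A(h).$$

A *point* is a tuple $p=(x_1,\dots,x_d)$ of unit vectors in $\mathbb C^n$. Write $\beta_k=\bigotimes_{j\ne k}x_j\in\mathbb C^N$. For a tensor $T$, let $T_{k,i}$ be its $i$-th slice in mode $k$, and define
$$G_p(T)=\big(\langle T_{k,i},\beta_k\rangle\big)_{k\le d,\ i\le n}\in\mathbb C^{dn},\qquad s_{\min}(T)=\min_p\|G_p(T)\| .$$
Then $\operatorname{Det}T=0$ if and only if $s_{\min}(T)=0$. Since $\|G_p(T)\|\le\sqrt d\,\|T\|$, the distance from $T$ to any degenerate tensor is at least $s_{\min}(T)/\sqrt d$.

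Multiplying a factor $x_k$ by a unit scalar does not change $\|G_p(T)\|$. We say that $p'$ is *within $\delta$* of $p$ if, after such multiplications, $\|x_k'-x_k\|\le\delta$ for all $k$.

For a complex array $a$, put $\eta(a)=\min_{|w|=1}\|\operatorname{Re}wa\|$. The quadratic form $w\mapsto\|\operatorname{Re}wa\|^2$ on $\mathbb C=\mathbb R^2$ has eigenvalues $\eta(a)^2$ and $\|a\|^2-\eta(a)^2\ge\|a\|^2/2$. After a rotation we have $x_k=u_k+\mathrm iv_k$, with real $u_k\perp v_k$ and $\|v_k\|=\eta_k:=\eta(x_k)$. Deleting entries does not increase $\eta$, and
$$\eta(a\otimes b)\ge\eta(a)\|b\|,\qquad \max_{j\ne k}\eta_j\le\eta(\beta_k)\le\sum_{j\ne k}\eta_j. \tag{1}$$
At a given scale $\delta$ we write $\tilde\eta=\max(\eta,\delta)$.

### 2.2 Random Tensor Model

Let $\xi$ be a bounded, nonconstant real random variable, and put $q=\max_t\Pr(\xi=t)$. Let $T$ be an $n\times\cdots\times n$ tensor of order $d$ whose entries are independent copies of $\xi$. Define
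$$\rho=\tfrac14\left(\tfrac38\right)^{d-2}\ \text{ if $\xi$ is uniform on }\{-1,1\},\qquad \rho=q^d\ \text{ otherwise}.$$

**Theorem 1.** *Let $d\ge3$.*

1. *(Invertibility) For every $\rho'>\rho$ there is $\Lambda=\Lambda(d,\xi,\rho')$ such that, for all large $n$,*
$$\Pr\{s_{\min}(T)\le e^{-\Lambda n}\}\le(\rho')^n .$$
2. *(Sharp Rate) If $\xi$ is uniform on $\{-1,1\}$, or if $\Pr(\xi=0)=q$, then*
$$\Pr\{\operatorname{Det}T=0\}=(\rho+o(1))^n .$$

### 2.3 Singularity Rate: Tensor vs Matrix

Table 1 compares these rates with the matrix rates of Tikhomirov (2020). For matrices, the rate is attained by a zero row or by two equal rows. For tensors, a zero slice or two equal slices is far too unlikely. The rate is instead attained by linear relations among a few fibers in every mode.

**Table 1.** Base of the singularity probability.

| Entries | $d=2$ | $d=3$ | $d\ge3$ |
|---|---|---|---|
| uniform on $\{-1,1\}$ | $1/2$ | $3/32$ | $\frac14(\frac38)^{d-2}$ |
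| Bernoulli$(t)$, $0<t\le1/2$ | $1-t$ | $(1-t)^3$ | $(1-t)^d$ |

## 3 Small Ball Estimates

From now on we rescale so that $\operatorname{Var}\xi=1$, and write $T^\circ=T-ET$. We fix a large constant $L$. Constants $C,c>0$ may depend on $d,\xi,L$, and also on the parameter $\theta$ in Proposition 2 and Section 5. We always take $n$ large in terms of all fixed parameters.

The first lemma reduces a neighborhood of a point to its center.

**Lemma 1 (Discretization).** *There are a constant $B$ and an event $\mathcal E$, with $\Pr(\mathcal E)\ge1-e^{-Ln}$, having the following property. For each $p$ and $0<\delta\le1$ there is a deterministic set of at most $n^C$ vectors $z\in\mathbb C^{dn}$ such that, on $\mathcal E$, if $\|G_{p'}(T)\|\le\delta\sqrt n$ for some $p'$ within $\delta$ of $p$, then*
$$\|G_p(T^\circ)-z\|\le B\delta\sqrt n$$
*for one of these $z$. If $E\xi=0$, only $z=0$ is needed.*

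Accordingly, define
$$\mathcal L(p,\delta)=\sup_z\Pr\{\|G_p(T^\circ)-z\|\le B\delta\sqrt n\}.$$
The Fourier variables dual to $G_p$ are tangent tensors. For $\lambda=(\lambda_1,\dots,\lambda_d)\in\mathbb C^{dn}$, put
$$\tau(\lambda)=\sum_kx_1\otimes\cdots\otimes\lambda_k\otimes\cdots\otimes x_d,\qquad F=\operatorname{Re}\tau(\lambda),\qquad K(\lambda)=\sum_\omega[\![F_\omega]\!]^2 .$$
Then $\langle\lambda,G_p(T)\rangle=\langle\tau(\lambda),T\rangle$ and $\|F\|\le\sqrt d\,\|\lambda\|$.

Let $U_k\subset\mathbb R^n$ be a plane containing $u_k$ and $v_k$. An index $i$ is *light* in mode $k$ if the projection of the $i$-th coordinate vector onto $U_k$ has squared norm at most $n^{-1/2}$. All but $2\sqrt n$ indices are light. Let $\mathcal I$ be the set of entries of $[n]^d$ with at least two light indices. Define a quadratic form on $\mathbb C^{dn}=\mathbb R^{2dn}$ by
$$Q(\lambda)=\sum_{\omega\in\mathcal I}F_\omega^2+n^{-0.2}\|F\|^2+\delta^2\|\lambda\|^2 .$$

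**Lemma 2 (Fourier Bound).** *Let $0<\delta\le1$. There are constants $C_0,c_0$ such that, with $\mathcal B=\{\lambda:\|\lambda\|\le C_0\sqrt n/\delta\}$, the following hold.*

1. $\displaystyle\mathcal L(p,\delta)\le(C\delta)^{2dn}\int_{\mathcal B}e^{-c_0K(\lambda)}\,d\lambda$.
2. *The part of this integral on which $\|F\|\le n^{0.6}$ is at most $C^n(\det Q)^{-1/2}$.*
3. *Let $\mathcal N_k\subset\mathbb R^n$ consist of the vectors orthogonal to $U_k$ and supported on light indices, so that $\dim\mathcal N_k\ge n-3\sqrt n$. Let $\beta_k^\circ$ be the restriction of $\beta_k$ to the entries with at least one light index. On $\mathcal N=\bigoplus_k\mathcal N_k\otimes\mathbb C$,*
$$\sum_{\omega\in\mathcal I}F_\omega^2=\sum_{k,i}\|\operatorname{Re}\lambda_{k,i}\beta_k^\circ\|^2,\qquad\|F\|^2=\sum_{k,i}\|\operatorname{Re}\lambda_{k,i}\beta_k\|^2 .$$

## 4 Compressible Points

A unit vector is *$\theta$-compressible* if it lies within distance $\theta$ of a vector with at most $\theta n$ nonzero entries. Otherwise it is *$\theta$-incompressible*. Points whose factors are all compressible determine the rate.

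**Proposition 1.** *For every $\rho''>\rho$ there is $\theta\in(0,1)$ such that the following event has probability at most $(\rho'')^n$: $\mathcal E$ holds, and $\|G_p(T)\|\le\theta\sqrt n$ at some point whose factors are all $\theta$-compressible.*

Points with factors of both kinds are negligible.

**Proposition 2.** *For every $\theta\in(0,1)$ there is $\theta'\in(0,\theta)$ such that the following event has probability at most $e^{-Ln}$: $\mathcal E$ holds, and $\|G_p(T)\|\le\theta'\sqrt n$ at some point each of whose factors is either $\theta$-incompressible or $\theta'$-compressible, with both kinds present.*

## 5 Incompressible Points

Fix $\Lambda\ge1$ and let $e^{-\Lambda n}\le\delta\le1$. We will use three further parameters $\varepsilon,\sigma\in(0,1/4)$ and $S\ge1$. The constants $C,c$ never depend on $\Lambda,\varepsilon,\sigma,S$. Constants written $C_*$ may depend on them.

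### 5.1 Regularity

Put $M=1/(\delta\log n)$ and $W=M\sqrt N$. A point is *$\delta$-regular* if the following hold for every $k$ and all complex $\zeta,w$.

- **(R1)** If $|\zeta|\le M\sqrt n$ and $|\operatorname{Re}\zeta x_k|_{\rm av}\ge1$, then $[\![\operatorname{Re}\zeta x_k]\!]>\varepsilon$.
- **(R2)** If $|w|\le W$ and $|\operatorname{Re}w\beta_k|_{\rm av}\ge S$, then $|\widehat A(\operatorname{Re}w\beta_k)|<\sigma$.

Regularity persists as $\delta$ increases, and every point is $\delta$-regular when $\delta\log n>1$.

A *class* is a set of points on which each $\tilde\eta_k$ lies in a fixed dyadic interval. There are $O(n^d)$ classes. The quantity
$$\Gamma=\prod_k(\delta^2/\tilde\eta_k)^{n-1}$$
is constant on a class up to a factor $C^n$. A *$\delta$-net* of a set of points is a subset such that every point of the set is within $\delta$ of a member.

**Lemma 3 (Counting).**

1. *Every subset of a class has a $\delta$-net of size at most $C^n/\Gamma$.*
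2. *Given $\varepsilon$ and $\sigma$, one can choose $S$ so that every subset of a class consisting of points that are not $(\delta/2)$-regular has a $\delta$-net of size at most $C^n\delta^{-C}\varepsilon^n/\Gamma$.*

### 5.2 Rigidity of Tangent Tensors

Regularity concerns only the rank one arrays $x_k$ and $\beta_k$. The next result shows that it controls every tangent tensor. Put $K_{\max}=C_1\Lambda n^2$, with $C_1$ so large that $e^{-c_0K_{\max}}\operatorname{vol}\mathcal B\le e^{-n^2}$.

**Proposition 3 (Rigidity).** *Given $\Lambda$ and $\varepsilon$, there is $\sigma$ such that the following hold for every fixed $S$. Let $\delta\le n^{-0.05}$, let $p$ be $\delta$-regular, and let $\lambda\in\mathcal B$.*

1. *If $K(\lambda)\le K_{\max}$, then $|F_\omega|\le1/4$ for all but an $o(1)$ fraction of the entries.*
2. *If $K(\lambda)\le n^{1.1}$, then $\|F\|\le n^{0.6}$.*
3. *For $n^{1.1}\le K\le K_{\max}$,*
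$$\operatorname{vol}\{\lambda\in\mathcal B:K(\lambda)\le K\}\le e^{o(K)}\prod_k\tilde\eta(\beta_k)^{-n}.$$

*All error terms are uniform in $p,\delta,\lambda$ and $K$.*

*Remark 3.1:* The assumption $d\ge3$ gives $K_{\max}/n^d=O(1/n)$. The rounding errors are then small enough that a random signed sum of $\gamma n$ of them is still small, for a small constant $\gamma$. Such sums can resolve exponentially fine scales.

### 5.3 Small Ball Probability

Put $b=2d(d+1)$. A point is *separated* at scale $\delta$ if each $\eta_k$ is at most $\delta$ or at least $\delta^{1/b}$.

**Proposition 4.** *Choose $\sigma$ as in Proposition 3. Let $p$ be $\delta$-regular, with all factors $\theta$-incompressible. Then*

1. *(General Bound) $\mathcal L(p,\delta)\le C^n\delta^{-2d}\,\Gamma$;*
2. *(Separated Bound) $\mathcal L(p,\delta)\le C^n\delta\,\Gamma$ if $p$ is separated at scale $\delta$.*

The factor $\delta$ in the second bound comes from the one surplus equation. It beats $C^n$ once $\delta$ is exponentially small. Points that lose regularity before that scale are handled by the factor $\varepsilon^n$ in Lemma 3.

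## 6 Discussion

We have found the exponential rate of degeneracy for sign and Bernoulli tensors of every order $d\ge3$, together with a quantitative bound for all bounded entry distributions.

Some questions remain. We have not determined the subexponential factor in the probability, or the best $\Lambda$. When the largest atom is not at zero, the bound $q^d$ need not be sharp, as the sign case shows. We have also not treated unbounded entries or formats with unequal sides.

## Appendix

### Proof of Lemma 1

Let $\mathcal E$ be the event that $|\langle T^\circ,x_1\otimes\cdots\otimes x_d\rangle|\le C\sqrt n$ at all points. Hoeffding's inequality on a $1/(4d)$-net of size $e^{O(n)}$ gives $\Pr(\mathcal E)\ge1-e^{-Ln}$ for large $C$. On $\mathcal E$, multilinearity gives $\|G_p(T^\circ)-G_{p'}(T^\circ)\|\le C\delta\sqrt n$.

The vector $G_{p'}(ET)$ is constant on each of its $d$ blocks, and lies within $n^C\delta$ of $G_p(ET)$. Its possible values therefore lie in a ball of radius $n^C\delta$ in a space of real dimension $2d$. Cover this ball by $n^C$ balls of radius $\delta$, and take the negatives of their centers as the vectors $z$. ∎

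### Proof of Lemma 2

*Part 1.* Esseen's inequality (see Rudelson and Vershynin, 2009) states that a random vector $X\in\mathbb R^m$ satisfies
$$\sup_z\Pr\{\|X-z\|\le\sqrt m\}\le C^m\int_{\|t\|\le\sqrt m}|Ee^{2\pi\mathrm i\langle t,X\rangle}|\,dt .$$
Apply it to $X=G_p(T^\circ)/\delta$ with $m=2dn$, covering a ball of radius $B\sqrt n$ by $C^n$ balls of radius $\sqrt m$. Substituting $t=\delta\bar\lambda$, the integrand becomes $\prod_\omega|Ee^{2\pi\mathrm iF_\omega\xi}|$.

Let $\xi'$ be the difference of two independent copies of $\xi$. It is bounded, and $\Pr(|\xi'|\ge1)\ge c$. Since $1-\cos2\pi t\ge8[\![t]\!]^2$, we have $|Ee^{2\pi\mathrm it\xi}|\le\exp(-4E[\![t\xi']\!]^2)$. By Jensen's inequality, the integrand is at most $E[e^{-c_0K(\xi'\lambda)}\mid|\xi'|\ge1]$, where we may take $c_0\le1$. Rescaling $\lambda$ by $\xi'$ proves the claim.

*Part 2.* Split each $\lambda_k$ along $U_k$ and $U_k^\perp$. This writes $F$ as a sum of $d+1$ orthogonal terms, lying in $\bigotimes_jU_j$ and in the spaces $U_k^\perp\otimes\bigotimes_{j\ne k}U_j$. An entry $\omega\in\mathcal I$ has a light index outside any given mode. Hence, with $\mu=n^{-0.2}$,
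$$F_\omega^2\le(d+1)n^{-1/2}\|F\|^2\le\mu Q(\lambda).$$
Put $Q_0=\mu\|F\|^2+\delta^2\|\lambda\|^2$. On the region considered, $Q_0+\mu\sum_{\mathcal I}F_\omega^2\le Cn$. The integral is therefore at most
$$C^n\int\exp\Big(-c_0\Big[\sum_{\omega\in\mathcal I}\big([\![F_\omega]\!]^2+\mu F_\omega^2\big)+Q_0\Big]\Big)d\lambda .$$

Pass to coordinates in which $Q$ is the identity, which produces the factor $(\det Q)^{-1/2}$. Write $F_\omega=\sqrt{c_\omega}\langle a_\omega,\lambda\rangle$ with unit vectors $a_\omega$ and $c_\omega\le\mu$, omitting zero functionals. Diagonalize $Q_0$ in the same form. The result is a decomposition $\sum_jc_ja_ja_j^{\mathsf T}=I$ with $\sum_jc_j=2dn$. For any such decomposition, the geometric Brascamp–Lieb inequality (Ball, 1989) gives
$$\int\prod_jf_j(\langle a_j,\lambda\rangle)^{c_j}d\lambda\le\prod_j\Big(\int f_j\Big)^{c_j}.$$
The functions arising from $Q_0$ are $e^{-c_0t^2}$. The others are
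$$f_\omega(t)=\exp\big(-c_0[\![\sqrt{c_\omega}\,t]\!]^2/c_\omega-c_0\mu t^2\big).$$
The periodic factor has integral at most $C$ over a period, and its period is at least $\mu^{-1/2}$. Thus $\int f_\omega\le C$, which proves the claim.

*Part 3.* Consider the cross term between modes $k$ and $j$, and fix all indices except the $k$-th. The two arrays become vectors in $\mathcal N_k$ and $U_k$, which are orthogonal. Membership in $\mathcal I$ is the same for all light values of the $k$-th index, so the cross term also vanishes in the sum over $\mathcal I$. The diagonal terms are as stated. ∎

### Proof of Proposition 1

Throughout this proof, $o_\theta(1)$ tends to zero with $\theta$, uniformly in large $n$. All points under consideration are within $3\theta$ of one of $e^{o_\theta(1)n}$ points whose factors have supports $I_k$ of size at most $\theta n$. Fix one such point and a vector $z$ from Lemma 1, applied with $\delta=3\theta$.

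For $i\notin I_k$, the coordinate $(k,i)$ of $G_p(T^\circ)$ uses only the entries with $k$-th index $i$ and with $j$-th index in $I_j$ for all $j\ne k$. These sets of entries are disjoint, so the coordinates are independent. If $\|G_p(T^\circ)-z\|\le3B\theta\sqrt n$, all but $C\theta n$ of them are within $\sqrt\theta$ of the corresponding coordinate of $z$. The probability of this event is at most
$$e^{o_\theta(1)n}\Big(\prod_k\pi_k\Big)^{(1-C\theta)n},\qquad\pi_k=\sup_y\Pr\{|\langle\Xi,\beta_k\rangle-y|\le\sqrt\theta\}.$$
Here $\Xi$ is an array of independent copies of $\xi-E\xi$. For signs, we take only $y=0$ in the definition of $\pi_k$. It remains to show that $\prod_k\pi_k\le\rho+o_\theta(1)$.

If some entry of $\beta_k$ has modulus at least $\theta^{1/4}$, conditioning on the other variables gives $\pi_k\le q+o_\theta(1)$. Otherwise the Berry–Esseen theorem, applied to the real or imaginary part, gives $\pi_k\le C\theta^{1/4}$. This settles the general case.

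For signs, put $a=\theta^{1/(8d)}$, and call a coordinate of $x_j$ *large* if its modulus is at least $a^2$. Suppose the remaining coordinates of some $x_j$ have norm at least $a$. For $k\ne j$, the array $\beta_k$ then has a subarray of norm at least $a$ with entries at most $a^2$ in modulus. Berry–Esseen gives $\pi_k\le Ca$.

Otherwise, let $s_j\ge1$ be the number of large coordinates of $x_j$, and put $m_k=\prod_{j\ne k}s_j$. If some $m_k=1$, then $\beta_k$ has one dominant entry and a remainder of squared norm at most $da^2$. Chebyshev's inequality gives $\pi_k\le Ca^2$.

In the remaining case, at least two of the $s_j$ exceed one. Then every $m_k\ge2$, and at least $d-2$ of them are at least $4$. The array $\beta_k$ has $m_k$ entries of modulus at least $\theta^{1/4}$. After a rotation, any two or four of them have real parts of modulus at least $c\theta^{1/4}>\sqrt\theta$.

Erdős (1945) showed that a sum of $m$ random signs, with real coefficients of modulus greater than $t$, lies in a given interval of length $2t$ with probability at most $2^{-m}\binom m{\lfloor m/2\rfloor}$. Hence every $\pi_k\le1/2$, and at least $d-2$ of them are at most $3/8$. ∎

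### Proof of Proposition 2

Let $\delta$ be a small constant, chosen below. Take $\theta'<\min(\theta,\delta)$ so small that the $\theta'$-compressible vectors can be covered by $2^n$ balls of radius $\delta/2$.

Fix the set $I$ of incompressible factors and the light indices of those factors. For $j\in I$, let $x_j^\circ$ be the restriction of $x_j$ to its light indices, and fix the dyadic size of $\chi_j=\max(\eta(x_j^\circ),\delta)$. These data have $e^{o(n)}$ possible values.

Rotate $x_j$ so that $\|\operatorname{Im}x_j^\circ\|\le\chi_j$, and cover its real and imaginary parts separately. The points with the given data then have a $\delta$-net of size at most $C^n\prod_{j\in I}(\chi_j/\delta^2)^n$.

Since $\delta$ is constant, $\|F\|\le n^{0.6}$ throughout $\mathcal B$. If $j\in I$ and $k\ne j$, then $\|\beta_k^\circ\|\ge\theta$ and, by (1), $\eta(\beta_k^\circ)\ge\eta(x_j^\circ)$. Use Lemma 2, eigenvalue interlacing on $\mathcal N$, and $Q\ge\delta^2\|\lambda\|^2$. For any set of modes $k$, each assigned an index $j(k)\in I\setminus\{k\}$, we obtain
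$$\mathcal L(p,\delta)\le C^n\prod_k(\delta^2/\chi_{j(k)})^n .$$

We can choose $|I|+1$ modes so that every $j\in I$ is assigned at least once. If $|I|\ge2$, use a cyclic assignment on $I$ and one mode outside $I$. If $|I|=1$, use two modes outside $I$. The extra mode contributes at most $\delta^n$. By Lemma 1, the total probability is at most $(C\delta)^n$, which is at most $e^{-Ln}$ for small $\delta$. ∎

### Proof of Lemma 3

*Part 1.* The direction of $u_k$ requires $C^n\delta^{-(n-1)}$ net points. Given that direction approximately, $v_k$ is close to an $(n-1)$-dimensional ball of radius $\tilde\eta_k$, and requires $C^n(\tilde\eta_k/\delta)^{n-1}$ points. Finally $\|u_k\|^2=1-\|v_k\|^2$. Multiply over $k$, and choose one representative from each nonempty cell.

*Part 2.* We first prove two Gaussian estimates. Let $g_1,\dots,g_r$ be independent $n\times2$ standard Gaussian matrices. For a core $H\in(\mathbb R^2)^{\otimes r}$, put $h=(g_1\otimes\cdots\otimes g_r)H$. Fix $f,R,L'>0$ and $\sigma$. If $\|H\|$ exceeds a suitable constant, each of the following holds with probability at least $1-e^{-L'n}$.

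- **(i)** No interval of length $R$ contains more than a fraction $f$ of the entries of $h$.
- **(ii)** If $r\ge2$, then $|\widehat A(h)|<\sigma/2$.

For $r=1$, the entries are independent normals with standard deviation $\|H\|$. Thus (i) fails with probability at most $2^n(R/\|H\|)^{fn-1}$.

For $r\ge2$, condition on $g_2,\dots,g_r$. Each mode-1 fiber of $h$ has the form $g_1y_\omega$ with $y_\omega\in\mathbb R^2$. One coordinate of $(y_\omega)_\omega$ is an array of the same type and of order $r-1$, whose core has norm at least $\|H\|/\sqrt2$. By induction, with probability as close to one on the exponential scale as we wish, all but a fraction $f/2$ of the fibers have standard deviation above any prescribed constant. The case $r=1$ and a union bound over these fibers give (i).

For (ii), the mode-1 slices $h_i$ are conditionally independent. When (i) holds for the chosen coordinate of $(y_\omega)$,
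$$E|\widehat A(h_i)|^2=\operatorname{avg}_{\omega,\omega'}e^{-2\pi^2\|y_\omega-y_{\omega'}\|^2}\le f+e^{-R^2}.$$
If (ii) fails, at least $\sigma n/4$ slices have $|\widehat A(h_i)|\ge\sigma/4$. This has conditional probability at most $2^n\{16(f+e^{-R^2})/\sigma^2\}^{\sigma n/4}$. Taking $f$ small and $R$ large proves (ii).

Now write each point of the given set as $(u_k,v_k)_k\in\mathbb R^{2dn}$. Take a maximal $(\delta/2)$-separated subset, in the maximum of the $2d$ Euclidean distances. This is a $\delta$-net, and the balls of radius $\delta/4$ about its members are disjoint.

Give the $u_k$ and $v_k$ independent Gaussian coordinates, with variances $1/n$ and $\tilde\eta_k^2/n$. Here $\tilde\eta_k$ denotes the upper end of its dyadic interval. Each ball has measure at least $c^n\prod_k(\delta^2/\tilde\eta_k)^n\ge c^n\delta^{2d}\Gamma$. It suffices to show that the union of the balls has measure at most $C^n\delta^{-C}\varepsilon^n$.

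Each center violates (R1) or (R2) at scale $\delta/2$, with a witness satisfying $|\zeta|\le2M\sqrt n$ or $|w|\le2W$. Round the witness to a Gaussian integer, which leaves $n^C\delta^{-2}$ choices. Rounding the witness and moving within the ball change the relevant array by $O(1/\log n)$ in $|\cdot|_{\rm av}$.

For (R1), the ball therefore lies in $\{[\![\operatorname{Re}\zeta x_k]\!]\le2\varepsilon\}$. The violation at the center forces $|\operatorname{Re}\zeta|+\tilde\eta_k|\operatorname{Im}\zeta|\ge\sqrt n/2$. So $\operatorname{Re}\zeta x_k$ has independent Gaussian coordinates of variance at least $c$. Their fractional parts have bounded densities, and the event has measure at most $(C\varepsilon)^n$.

For (R2), the ball lies in $\{|\widehat A(\operatorname{Re}w\beta_k)|\ge\sigma/2\}$. The array $\operatorname{Re}w\beta_k$ is of the Gaussian type above, with $r=d-1\ge2$ and a core $H$ determined by $w$ and the class. The violation at the center forces $\|H\|\ge cS$. By (ii), the event has measure at most $\varepsilon^n$ when $S$ is large. ∎

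### Proof of Proposition 3

Fix a mode $k$, and write $x=x_k$, $\beta=\beta_k$ and $\lambda_i=\lambda_{k,i}$. The slices of $F$ in this mode are
$$F_i=\operatorname{Re}(x_i\alpha)+\operatorname{Re}(\lambda_i\beta),$$
where $\alpha\in\mathbb C^N$ satisfies $\|\alpha\|\le C\sqrt n/\delta$. Recall that $N\ge n^2$ and $W\ge n/(\delta\log n)$.

We use the following consequence of (R2). If $|y|\le W$, $t\le1/20$, and $[\![\operatorname{Re}y\beta_\omega]\!]\le t$ on at least three quarters of the entries, then
$$|\operatorname{Re}y\beta|_{\rm av}\le40S\,(t+|y|/W). \tag{2}$$
To see this for $y\neq0$, let $m=\lfloor\min\{1/(20t),W/|y|\}\rfloor\ge1$. Then $A(\operatorname{Re}my\beta)\ge\frac34\cos\frac\pi{10}-\frac14>\sigma$. By (R2), $m|\operatorname{Re}y\beta|_{\rm av}<S$, which gives (2).

**Step 1: a tilted random walk.** Let $\ell=\lceil\gamma n\rceil$, where $\gamma=\gamma(\Lambda,\varepsilon)\in(0,1)$ is chosen in Step 2. Choose $\sigma$ with $(4\sigma)^\gamma\le e^{-3\Lambda}$. Put $W_1=(\log n)/\delta$ and $W_2=n^{0.6}/\delta$. Let $f$ be the centered Gaussian density on $\mathbb C$ with variance $W_1^2$ in each real coordinate. For $h\in\mathbb R^N$, define
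$$\Psi(h)=\frac1Z\int A(h+\operatorname{Re}w\beta)^{2\ell}f(w)\,dw,$$
where $Z$ is chosen so that $\Psi(0)=1$.

Let $Y\in\mathbb Z^N$ be a sum of $2\ell$ independent, uniformly chosen signed coordinate vectors. Let $\nu$ be its law reweighted by $\exp(-2\pi^2W_1^2|\langle Y,\beta\rangle|^2)$ and normalized. Since $Ee^{2\pi\mathrm i\langle Y,h\rangle}=A(h)^{2\ell}$, we have
$$\Psi(h)=E_\nu\cos2\pi\langle Y,h\rangle .$$

Consider the symmetric convex set $\mathcal D=\{w:|w|\le2W_2,\ |\operatorname{Re}w\beta|_{\rm av}\le S\}$, which contains the unit disc. On $\mathcal D/n$ we have $A(\operatorname{Re}w\beta)^{2\ell}\ge1/2$ and $f\ge f(0)/2$. Thus
$$Z\ge\frac{f(0)\operatorname{area}\mathcal D}{4n^2}\ge\frac{\delta^2}{8n^2\log^2n}. \tag{3}$$

For any $h$, the set of $w$ with $|w|\le W_2$ and $|A(h+\operatorname{Re}w\beta)|\ge2\sqrt\sigma$ is covered by at most $1/\sigma$ translates of $\mathcal D$. Indeed, suppose $w_1,\dots,w_m$ lie in this set and their differences lie outside $\mathcal D$. The arrays $e^{2\pi\mathrm i\operatorname{Re}w_j\beta}$ are unit vectors for the averaged Hermitian inner product. By (R2), their Gram matrix has norm at most $1+m\sigma$. Each has inner product at least $2\sqrt\sigma$ in modulus with $e^{-2\pi\mathrm ih}$. Hence $4\sigma m\le1+m\sigma$, and a maximal such family gives the cover.

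By (3), this set has $f$-measure at most $C_*n^2Z$. The other $w$ with $|w|\le W_2$ contribute at most $(4\sigma)^\ell\le e^{-3\Lambda n}=o(Z)$ to the integral. The tail $|w|>W_2$ has measure $\exp(-n^{1.2}/(2\log^2n))=o(Z)$. Consequently, for any $t\in(0,1)$,
$$\text{the region }\{|w|>W_2\}\cup\{|A|\le t\}\text{ contributes at most }C_*n^2t^{2\ell}+o(1)\text{ to }\Psi(h). \tag{4}$$

We deduce three properties of $\Psi$.

**(a)** $1-\Psi(h)\le C\ell[\![h]\!]^2+o(1)$.

For any $h'$, the average of $A(h'+h)$ and $A(h'-h)$ is $\operatorname{avg}_\omega\cos(2\pi h'_\omega)\cos(2\pi h_\omega)$. This differs from $A(h')$ by at most $2\pi^2[\![h]\!]^2$. If $|A(h')|\ge1/2$, convexity gives
$$\tfrac12\{A(h'+h)^{2\ell}+A(h'-h)^{2\ell}\}\ge A(h')^{2\ell}(1-8\pi^2\ell[\![h]\!]^2).$$
Integrate with $h'=\operatorname{Re}w\beta$. Then use $\Psi(h)=\Psi(-h)$ and (4), applied to $\Psi(0)$ with $t=1/2$.

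**(b)** $1-\Psi(\operatorname{Re}y\beta)\le|y|^2/(2W_1^2)$.

This follows by a change of variables from $f(w+y)+f(w-y)\ge2f(w)e^{-|y|^2/(2W_1^2)}$.

**(c)** If $\Psi(h/2)\ge1/2$, there is $w$ with $|w|\le2W_2$ and $[\![h+\operatorname{Re}w\beta]\!]\le\kappa:=n^{-0.45}$.

By (4) with $t=1-n^{-0.95}$, some $w'$ with $|w'|\le W_2$ has $|A(h/2+\operatorname{Re}w'\beta)|>t$. Take $w=2w'$, and use $1-|\cos2\pi a|\ge c[\![2a]\!]^2$.

**Step 2: use of (R1).** Assume $K(\lambda)\le K_{\max}$, and put $\zeta=\langle Y,\alpha\rangle$. We have
$$\operatorname{avg}_i[\![F_i]\!]^2\le C_1\Lambda/n,\qquad\operatorname{avg}_i|\lambda_i|^2=o(W_1^2).$$
Use (a), (b) and the inequality $1-\cos(a+a')\le2(1-\cos a)+2(1-\cos a')$. They give
$$8E_\nu[\![\operatorname{Re}\zeta x]\!]^2\le\operatorname{avg}_i\{1-\Psi(\operatorname{Re}x_i\alpha)\}\le C\gamma\Lambda+o(1).$$
Choose $\gamma$ so small that $\nu\{[\![\operatorname{Re}\zeta x]\!]>\varepsilon\}\le0.05$.

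For complex $t$ with $|t|\le\delta/\log n$, property (a) gives
$$1-\Psi(\operatorname{Re}t\alpha)\le C\ell|t|^2\|\alpha\|^2/N+o(1)=o(1).$$
The truncation inequality for characteristic functions, applied to $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta$, shows that $|\zeta|\le2(\log n)/\delta\le M\sqrt n$ with $\nu$-probability $1-o(1)$. By (R1), $|\operatorname{Re}\zeta x|_{\rm av}<1$ with $\nu$-probability at least $0.9$.

By Markov's inequality, all but $o(n)$ indices $i$ satisfy
$$\nu\{|\operatorname{Re}\zeta x_i|\le\log n\}\ge0.8,\qquad[\![F_i]\!]\le\kappa,\qquad|\lambda_i|\le W_1 .$$
Fix such an $i$. Put $g=\operatorname{Re}x_i\alpha$ and $s_*=1/(100\log n)$. For $0\le s\le s_*$ we have $\Psi(sg)\ge0.8\cos(2\pi/100)-0.2>1/2$. By (c), for every $s\in[0,s_*]$ there is $w_s$ with $|w_s|\le2W_2$ such that
$$r_s:=sg+\operatorname{Re}w_s\beta\quad\text{satisfies}\quad[\![r_s]\!]\le\kappa .$$
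For sufficiently small $s$, we take $w_s=0$.

**Step 3: doubling.** Let $\Omega$ be the set of entries $\omega$ such that $|\operatorname{Re}y\beta_\omega|\le n^{0.1}|\operatorname{Re}y\beta|_{\rm av}$ for all $y$. The arrays $\operatorname{Re}y\beta$ form a space of dimension at most two, so $\Omega$ omits a fraction at most $2n^{-0.2}$ of the entries.

Let $\mathcal P(s)$ be the assertion that $|r_s(\omega)|<1/2$ for all but $800\kappa^2N$ entries of $\Omega$. It holds for small $s$. We show that $\mathcal P(s)$ implies $\mathcal P(2s)$ whenever $2s\le s_*$.

For $t\in[0,2]$ we have $r_{ts}-tr_s=\operatorname{Re}y\beta$ with $|y|\le6W_2$. On at least three quarters of the entries, both $[\![r_{ts}(\omega)]\!]\le4\kappa$ and $|r_s(\omega)|\le4\kappa$. By (2), $|\operatorname{Re}y\beta|_{\rm av}\le n^{-0.3}$. Hence
$$|r_{ts}(\omega)-tr_s(\omega)|\le n^{-0.2}\qquad(\omega\in\Omega). \tag{5}$$
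Since $[\![r_{ts}]\!]\le\kappa$, it follows that for each $t$, we have $[\![tr_s(\omega)]\!]\le1/10$ for all but $400\kappa^2N$ entries of $\Omega$.

If $|a|>1/10$, then $[\![ta]\!]>1/10$ for at least half of all $t\in[0,2]$. Averaging over $t$ therefore gives $|r_s(\omega)|\le1/10$ for all but $800\kappa^2N$ entries of $\Omega$. Now (5) with $t=2$ proves $\mathcal P(2s)$.

Thus $\mathcal P(s_*)$ holds, and $|r_{s_*}|$ coincides with its distance to $\mathbb Z$ on all but an $o(1)$ fraction of the entries. Write
$$F_i=r_{s_*}/s_*+\operatorname{Re}y\beta,\qquad y=\lambda_i-w_{s_*}/s_* .$$
Here $|y|\le CW_2\log n$. Applying (2) with $t=C\kappa\log n$ gives $|\operatorname{Re}y\beta|_{\rm av}=o(1)$. Both terms are therefore at most $1/8$ in modulus on all but an $o(1)$ fraction of the entries. This proves Part 1.

**Step 4: interpolation.** Let $K(\lambda)\le K$, with $n^{1.1}\le K\le K_{\max}$. If $\eta_k\ge1/M$, put $V_k=U_k$ and $\tilde x=x$. Otherwise put $V_k=\mathbb Ru_k$ and $\tilde x=u_k$.

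Every $v\in V_k$ with $|v|_{\rm av}=1$ has the form $\operatorname{Re}\zeta x$ with $|\zeta|\le M\sqrt n$. By (R1), $[\![v]\!]>\varepsilon$. Consequently,
$$\text{every }v\in V_k\text{ has at least }\varepsilon^2n\text{ entries with }|v_i|\ge\tfrac\varepsilon2|v|_{\rm av}. \tag{6}$$

Define $\tilde F$ by $\tilde F_i=\operatorname{Re}(\tilde x_i\alpha+\lambda_i\beta)$. Then $\|F-\tilde F\|\le C\sqrt n\log n$, so $\sum_\omega[\![\tilde F_\omega]\!]^2\le3K$. Put $t=\sqrt{K/n^d}\,\log n$. By Part 1 and Markov's inequality, $|F_\omega|$ and $|\tilde F_\omega|$ are at most $t$ on all but an $o(1)$ fraction of the entries.

Call $i$ *typical* if $|\lambda_i|\le W_1$ and $|\tilde F_i|\le t$ on 99% of the entries of the slice. All but $o(n)$ indices are typical. By (6), the typical rows of a basis matrix of $V_k$ have full rank. Among these rows choose $\dim V_k$ *pivots* $i_m$ that maximize the absolute determinant.

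Let $c^{(m)}\in V_k$ equal one at $i_m$ and zero at the other pivot, if there is one. By Cramer's rule, $|c^{(m)}_i|\le1$ at every typical $i$. By (6), $|c^{(m)}|_{\rm av}\le2/\varepsilon$. Since $\tilde x=\sum_m\tilde x_{i_m}c^{(m)}$,
$$\tilde F_i-\sum_mc_i^{(m)}\tilde F_{i_m}=\operatorname{Re}y_i\beta,\qquad y_i=\lambda_i-\sum_mc_i^{(m)}\lambda_{i_m}. \tag{7}$$
Moreover $\sum_i|y_i|^2\le C_*n\delta^{-2}\log^2n$. In particular $|y_i|\le W$ and $|y_i|\le n/\delta$.

Put $t_i=10[\![\tilde F_i]\!]+t\sum_m|c_i^{(m)}|$. Then $[\![\operatorname{Re}y_i\beta_\omega]\!]\le t_i$ on at least 97% of the entries, and $\sum_it_i^2\le C_*K\log^2n/N$.

Call $i$ *bad* if $t_i>1/20$. There are at most $C_*K\log^2n/n^2$ bad indices. Applying (2) to the others gives
$$\sum_{i\text{ not bad}}\|\operatorname{Re}y_i\beta\|^2\le C_*\sum_i\big(Nt_i^2+|y_i|^2/M^2\big)\le C_*K\log^2n. \tag{8}$$

**Step 5: proof of Part 2.** Take $K=n^{1.1}$. There are then no bad indices in any mode. Let $P_k$ be the orthogonal projection onto $V_k$, acting in mode $k$. By (7) and (8), $\|F-P_kF\|\le C_*\sqrt K\log n$. As in the truncated higher-order singular value decomposition (De Lathauwer, De Moor and Vandewalle, 2000), the tensor $H=P_1\cdots P_dF$ satisfies
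$$\|F-H\|\le\sum_k\|F-P_kF\|\le C_*\sqrt K\log n .$$

The mode-1 unfolding of $H$ has rank at most two. Apply (6) to its leading left singular vector. This shows that $|H_i|_{\rm av}\ge(\varepsilon/3)|H|_{\rm av}$ for a fraction $\varepsilon^2$ of the mode-1 slices. Repeating the argument within each slice, a fraction $\varepsilon^{2d}$ of the entries of $H$ have modulus at least $(\varepsilon/3)^d|H|_{\rm av}$.

On the other hand, $|H_\omega|\le t+|F-H|_{\rm av}\log n$ on all but an $o(1)$ fraction of the entries. Hence $\|H\|\le C_*\sqrt K\log^2n$, and so $\|F\|\le n^{0.6}$.

**Step 6: proof of Part 3.** Fix the pivots and the bad indices in every mode. There are at most $(n^22^n)^d$ choices, and they determine the vectors $c^{(m)}$.

Each pivot or bad coordinate of $\lambda$ lies in a disc of area at most $e^{3\Lambda n}$. Together these coordinates contribute at most $\exp\{C_*(n+K\log^2n/n)\}$ to the volume.

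Given the pivot coordinates, (7) and (8) confine every other $\lambda_{k,i}$ to a translate of
$$\{y:|y|\le n/\delta,\ \|\operatorname{Re}y\beta_k\|\le n^2\}.$$
This set has area at most $Cn^4/\tilde\eta(\beta_k)$. Multiplying these bounds and using $n\log n=o(K)$ proves Part 3. ∎

### Proof of Proposition 4

If $\delta>n^{-0.05}$, then $\|F\|\le n^{0.6}$ throughout $\mathcal B$. Otherwise, apply Proposition 3 and sum over dyadic values of $K$. The region $\|F\|>n^{0.6}$ then contributes at most $e^{-cn^{1.1}}\prod_k\tilde\eta(\beta_k)^{-n}$ to the integral in Lemma 2.

Order the factors so that $\eta_1\ge\dots\ge\eta_d$. By (1) and $d\ge3$,
$$\prod_k\tilde\eta(\beta_k)\ge\tilde\eta_1^{d-1}\tilde\eta_2\ge\frac{\tilde\eta_1}{\tilde\eta_d}\prod_k\tilde\eta_k. \tag{9}$$
Since $\delta\ge e^{-\Lambda n}$, that region contributes at most $\delta\Gamma$ to the bound on $\mathcal L(p,\delta)$. It remains to bound $\delta^{2dn}(\det Q)^{-1/2}$.

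*Comparison of forms.* Put $Q_1=\|F\|^2+\delta^2\|\lambda\|^2$. Incompressibility gives $\|\beta_k^\circ\|\ge\theta$. For $j\ne k$, restrict a third factor to its light indices. Then (1) gives $\eta(\beta_k^\circ)\ge\theta\eta_j$. Hence $\eta(\beta_k^\circ)\ge c\,\eta(\beta_k)$.

It follows that the two forms
$$\|\operatorname{Re}w\beta_k^\circ\|^2+\delta^2|w|^2\ \le\ \|\operatorname{Re}w\beta_k\|^2+\delta^2|w|^2$$
on $\mathbb R^2$ have comparable determinants. They are therefore comparable as forms. By Part 3 of Lemma 2, $Q\ge cQ_1$ on $\mathcal N$, which has codimension $O(\sqrt n)$. Also $Q\ge n^{-0.2}Q_1$ everywhere. Interlacing gives $\det Q\ge c^n\det Q_1$. Thus it suffices to bound
$$\Delta=\delta^{2dn}(\det Q_1)^{-1/2}.$$

*General bound.* The spaces $U_k^\perp\otimes\mathbb C$ and the *core* $\bigoplus_kU_k\otimes\mathbb C$ are mutually orthogonal, both for $Q_1$ and for the Euclidean form. The $k$-th space contributes at most $(\sqrt2\,\delta^2/\tilde\eta(\beta_k))^{n-2}$ to $\Delta$. The core contributes a factor $\Delta_0\le1$. By (9),
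$$\Delta\le C^n\delta^{-2d}\,\Gamma\,(\tilde\eta_d/\tilde\eta_1)^{n-1}\Delta_0. \tag{10}$$
This proves Part 1.

*Separated bound.* Let $\mathcal H$ consist of the $\lambda$ for which $\lambda_k$ is Hermitian-orthogonal to $x_k$ for all $k\ge2$. It has complex dimension $d(n-1)+1$, and $\|\tau(\lambda)\|=\|\lambda\|$ on it. There are three cases.

First, suppose every $\eta_k\le\delta$, so that $\Gamma=\delta^{d(n-1)}$. On $\mathcal H$,
$$\|\operatorname{Re}\tau(\lambda)\|^2+\|\operatorname{Re}\tau(\mathrm i\lambda)\|^2=\|\lambda\|^2 .$$
At least half of the eigenvalues of $\|F\|^2$ on $\mathcal H$ are therefore at least $1/2$. Thus $\Delta\le(C\delta)^{d(n-1)+1}\le C^n\delta\Gamma$.

Second, suppose $\eta_d\le\delta$ and $\eta_1\ge\delta^{1/b}$. Then $\tilde\eta_d/\tilde\eta_1\le\delta^{1/2}$, and (10) gives the claim.

Third, suppose every $\eta_k\ge\delta^{1/b}$. The tensor products of the vectors $x_k,\bar x_k$ form a basis of $\bigotimes_k(U_k\otimes\mathbb C)$. Its matrix has singular values between $c\prod_k\eta_k$ and $C$. For $\lambda$ in the core, $\tau$ involves only basis elements with at most one conjugated factor. The conjugate $\bar\tau$ involves only those with at least $d-1\ge2$ conjugated factors. Hence
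$$\|F\|=\tfrac12\|\tau+\bar\tau\|\ge c\,\|\tau\|\prod_k\eta_k .$$
The core meets $\mathcal H$ in a space of real dimension $2(d+1)$. Therefore
$$\Delta_0\le C\Big(\delta\Big/\prod_k\eta_k\Big)^{2(d+1)}\le C\delta^{2d+1},$$
and (10) again gives the claim. ∎

### Proof of Theorem 1

*Part 1.* Fix $\rho<\rho''<\rho'$, and choose $L$ with $e^{-L}<\rho''$. Take $\theta_0$ from Proposition 1. Apply Proposition 2 repeatedly to obtain $\theta_0>\theta_1>\dots>\theta_{d+1}$.

Each factor of a point is both $\theta_j$-compressible and $\theta_{j+1}$-incompressible for at most one $j\in\{0,\dots,d\}$. So for some $j$, no factor has this property. Every point is therefore covered by Proposition 1, or by one of the $d+1$ applications of Proposition 2, or has all its factors $\theta_d$-incompressible.

It remains to treat the last kind of point, on the event $\mathcal E$. Put $\theta=\theta_d$, which fixes the constants $C$ in Section 5. For a large constant $\Lambda_0$, set
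$$\Lambda=\Lambda_0b^d,\qquad\delta_j=\exp(-\Lambda_0b^jn)\quad(0\le j\le d).$$
Then choose $\varepsilon$ small, $\sigma$ by Proposition 3, and $S$ by Lemma 3, in that order.

Suppose first that $p$ is $e^{-\Lambda n}$-regular. The $d+1$ intervals $(\delta_j,\delta_j^{1/b})$ are disjoint, so one of them contains no $\eta_k$. Thus $p$ is both regular and separated at some scale $\delta_j$. For each scale and class, take a net of these points by Part 1 of Lemma 3. By Lemma 1 and Part 2 of Proposition 4, the probability that $\|G_p(T)\|\le e^{-\Lambda n}$ at one of these points is at most
$$\sum_jC^n\delta_j\le C^ne^{-\Lambda_0n}.$$
This is at most $e^{-Ln}$ when $\Lambda_0$ is large.

Suppose next that $p$ is not $e^{-\Lambda n}$-regular. Then, for one of the $O(n)$ scales $\delta=2^je^{-\Lambda n}\le1$, it is $\delta$-regular but not $(\delta/2)$-regular. Use Lemma 1, Part 2 of Lemma 3 and Part 1 of Proposition 4. Summing over scales and classes, the probability is at most $(Ce^{C\Lambda}\varepsilon)^n$. This is at most $e^{-Ln}$ when $\varepsilon$ is small.

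Altogether,
$$\Pr\{s_{\min}(T)\le e^{-\Lambda n}\}\le(\rho'')^n+(d+4)e^{-Ln}\le(\rho')^n$$
for large $n$. Undoing the normalization of $\xi$ only requires increasing $\Lambda$.

*Part 2.* Only the lower bounds remain. Let $e_1,e_2$ be the first two coordinate vectors.

Suppose $\Pr(\xi=0)=q$. With probability $q^{dn-d+1}$, the $d$ fibers through the entry $(1,\dots,1)$ all vanish. Then $G_p(T)=0$ at $p=(e_1,\dots,e_1)$.

For signs, take $x_1=x_2=(e_1-e_2)/\sqrt2$ and $x_k=e_1$ for $k\ge3$. With probability $1/16$, the four entries in $\{1,2\}^2\times\{1\}^{d-2}$ all equal one. In that case, the coordinates $(k,i)$ of $G_p(T)$ with $i$ in the support of $x_k$ vanish.

The other coordinates depend on disjoint sets of fresh entries. In modes 1 and 2, each is proportional to a sum of two signs and vanishes with probability $1/2$. In the other modes, each is proportional to a sum of four signs and vanishes with probability $3/8$. Therefore
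$$\Pr\{\operatorname{Det}T=0\}\ge\tfrac1{16}\,4^{-(n-2)}\left(\tfrac38\right)^{(d-2)(n-1)}\ge\rho^n .\qquad∎$$
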